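\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\DAlg}{\mathrm{DAlg}}
\newcommand{\Pic}{\widehat{\mathrm{Pic}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
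\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{De Rham cohomology as a commutative ring:\\ isogeny and Torelli theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We ask how much of a variety is remembered by the multiplication on its integral de Rham cohomology,
with no filtration and no Frobenius. We show that, over a ring of integers with a suitable $N$ inverted,
de Rham cohomology embeds abelian schemes up to $N$-power isogeny fully faithfully into augmented
derived commutative rings, or $\E_\infty$-rings. We also prove Torelli theorems for curves and K3 surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

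For a smooth proper scheme $X$ over a commutative ring $k$, write $\dR(X)=\RG(X,\Omega^\bullet_{X/k})$.
This is an $\E_\infty$-$k$-algebra, and Antieau's crystallization theorem~\cite[Sec.~11]{antieau}
refines it to a derived commutative $k$-algebra. This paper is about what that structure knows.

Over $\C$ it knows very little. The algebra $\dR(X)$ is formal~\cite{dgms}, so for an abelian variety it
depends only on the dimension and for a curve only on the genus. To recover geometry from cohomology
one usually adds a Hodge structure, a Galois action, or the crystalline Frobenii. Over a ring of integers,
we show that the multiplication alone is enough. Below, $\Map_*$ denotes the anima of maps of augmented
$k$-algebras, the augmentations being given by base points.

\begin{theorem}[Isogeny theorem]\label{thm:main}
Let $K$ be a number field, let $k=\Oc_K[1/N]$, and let $B$ be an abelian scheme over $k$.
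\begin{enumerate}
\item[{\em (1)}] Let $X$ be a pointed smooth proper $k$-scheme with geometrically connected fibers.
The anima $\Map_*(\dR(B),\dR(X))$ is discrete, and it is the same for $\E_\infty$-algebras and for derived
commutative algebras. A map is determined by its effect on $\Hh^1$, and this effect is $f^*$ for a unique
$f\in\Hom(\Alb X_K,B_K)\otimes\Q$.
\item[{\em (2)}] Suppose that $N$ is divisible by $2$ and by the primes ramified in $K$. For every abelian
scheme $A$ over $k$, pullback gives an equivalence
$$\Hom(A,B)\otimes\Z[1/N]\simeq\Map_*(\dR(B),\dR(A)).$$
Thus, de Rham cohomology is fully faithful on abelian schemes up to $N$-power isogeny.
\end{enumerate}
\end{theorem}

In particular, every multiplicative map $\dR(B)\to\dR(A)$ respects the Hodge filtration on cohomology,
the crystalline Frobenii, and the rational Betti structure at each complex place. This is an arithmetic
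phenomenon: over $K$, every linear map on $\Hh^1$ comes from a multiplicative map.

If no prime is inverted, one can recover a curve. For a semistable curve $X$ we let $\dR(X)$ be the
logarithmic de Rham cohomology $\RG(X,\Oc_X\to\omega_{X/k})$. Over $\Z$, this is a commutative ring spectrum
with homotopy groups $\Z$, $\Z^{2g}$, $\Z$ and with the cohomology ring of a surface of genus $g$.

\begin{theorem}[Torelli theorem for curves]\label{thm:curves}
Let $X$ and $Y$ be semistable curves over $\Z$ with smooth generic fibers of genus at least $2$. Suppose that
$\dR(X)\simeq\dR(Y)$ as $\E_\infty$-rings. Then there is an isogeny between the Jacobians of $X_\Q$ and $Y_\Q$
whose kernel is killed by $4$. If the $2$-torsion of the Jacobian of $X_\Q$ is an irreducible Galois module, then
$X_\Q\cong Y_\Q$.
\end{theorem}

Theorem~\ref{thm:torelli} is the version over a number field. The multiplication also sees the geometry of
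some simply connected varieties.

\begin{theorem}\label{thm:k3}
Let $X$ and $Y$ be smooth proper over $k=\Oc_K[1/N]$, with generic fibers K3 surfaces. If $\dR(X)\simeq\dR(Y)$ as
$\E_\infty$-$k$-algebras, then for every embedding $K\to\C$ the rational Hodge structures $\Hh^2(X(\C),\Q)$ and
$\Hh^2(Y(\C),\Q)$ are isomorphic.
\end{theorem}

These three theorems use almost all primes at once. If de Rham cohomology is replaced by its prismatic
deformation, one prime suffices and the hypothesis on $2$-torsion disappears.

\begin{theorem}\label{thm:bk}
Let $K$ be a finite extension of $\Q_p$ and let $\Sg$ be the Breuil--Kisin prism attached to a uniformizer.
Two smooth proper curves over $\Oc_K$ of genus at least $2$ are isomorphic if and only if their Breuil--Kisin
cohomologies are equivalent as $\E_\infty$-$\Sg$-algebras. No compatibility with Frobenius is required.
\end{theorem}

The proof of Theorem~\ref{thm:main} goes as follows. An $\E_\infty$-algebra has a formal Picard functor, which
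records the deformations of its unit module. For $\dR(A)$ this functor is the formal group of line bundles with
integrable connection on $A$. A multiplicative map therefore gives a homomorphism of formal groups with integral
coefficients, and a theorem of Bost makes a multiple of it algebraic. An argument with Tate modules bounds the
denominator, and descent along the augmentation shows that there are no higher homotopies.

\paragraph{Related work.}
The Diophantine input is not new. It is Bost's algebraicity theorem~\cite{bost}, which generalizes work of the
Chudnovskys~\cite{chudnovsky}. Its application to universal vector extensions is due to Bost and
Andr\'e~\cite[7.4.3]{andre}, who show that a linear map on $\Hh^1_{\dR}$ commuting with almost all crystalline
Frobenii is algebraic; see Tang~\cite{tang} for an account. What we add is that the ring structure supplies the
hypothesis of that theorem, together with the control of denominators and of the whole mapping anima.

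Viewing coconnective rings as homotopy types is the theory of affine stacks of To\"en~\cite{toen}. Over a field,
Mondal and Reinecke~\cite{mondal-reinecke} identify the unipotent fundamental group of an abelian variety with the
Cartier dual of the formal group of its dual, and they recover Artin--Mazur formal groups from unipotent homotopy
types. Sections~\ref{sec:exterior}--\ref{sec:connections} are a de Rham counterpart of this over a Dedekind base.
The model for our statements is Mandell's theorem that integral cochains determine nilpotent homotopy types of
finite type~\cite{mandell-integral}. Theorem~\ref{thm:k3} relies on the Mumford--Tate conjecture for products of K3
surfaces, and Theorem~\ref{thm:bk} is deduced from Mochizuki's pro-$p$ anabelian theorem~\cite{mochizuki}.

\paragraph{Outline.}
Section~\ref{sec:exterior} computes maps out of algebras with exterior cohomology. Sections~\ref{sec:picard}
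and~\ref{sec:connections} attach a formal group to de Rham cohomology. Theorem~\ref{thm:main} is proved in
Sections~\ref{sec:algebraization} and~\ref{sec:denominators}, and the other three theorems in
Sections~\ref{sec:curves},~\ref{sec:higher}, and~\ref{sec:bk}.

\paragraph{Open questions.}
We do not know whether the hypothesis on $2$-torsion in Theorem~\ref{thm:curves} is necessary, or whether a curve of
genus at least $2$ is determined by its de Rham cohomology over $\Z[1/N]$. In Theorem~\ref{thm:k3} we do not prove
that the given equivalence itself induces a morphism of Hodge structures.

\paragraph{Notation.}
We follow the conventions of~\cite{antieau}, except that we index cohomologically: $\Hh^i=\pi_{-i}$. Tensor products are
derived and are over $k$ if unadorned. We write $\CAlg_k$ and $\DAlg_k$ for the $\infty$-categories of $\E_\infty$ and of
derived commutative $k$-algebras. Until Section~\ref{sec:bk}, $K$ is a number field and $k\subset K$ is the ring of
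$S$-integers for a finite set of primes $S$. Curves have geometrically connected fibers. A formal Lie group over $k$
is a commutative formal group whose ring of functions is the completed symmetric algebra on a finitely generated
projective module. As $k$ is torsion-free, a homomorphism of formal Lie groups is determined by its derivative.

\section{Maps out of exterior algebras}\label{sec:exterior}

In this section an algebra is an object of $\CAlg_k$ or of $\DAlg_k$. We use two facts common to both settings.
Limits and pushouts are computed by limits and relative tensor products of modules; indeed,
$\DAlg_k\to\CAlg_k$ preserves limits and colimits~\cite[Prop.~4.2.27]{raksit}. And if $R$ is static and $D$ is
coconnective, then passing to the connective cover gives
\begin{equation}\label{eq:static}
\Map(R,D)\simeq\Hom_{k\text{-alg}}(R,\Hh^0D).
\end{equation}

\begin{definition}
A $k$-module $M$ has \emph{amplitude $\geq n$} if $\Hh^i(M\otimes Q)=0$ for all $i<n$ and all static $Q$.
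An augmented algebra $C=k\oplus\overline{C}$ is \emph{connected} if $\overline{C}$ has amplitude $\geq1$.
\end{definition}

Having amplitude $\geq n$ is preserved by extensions and filtered colimits, and these bounds add under tensor
products. If $M$ has amplitude $\geq0$, then $\Hh^0M$ is torsion-free, because $\Hh^{-1}(M\otimes k/r)=0$ for $r\neq0$.

\begin{example}\label{ex:connected}
If $X$ is pointed, smooth, and proper with geometrically connected fibers, then $\dR(X)$ is connected: it is perfect,
and $\Hh^0_{\dR}$ of each fiber is one-dimensional. If $X$ is an abelian scheme, then $\Hh^*\dR(X)$ is the exterior algebra
on the projective module $\Hh^1\dR(X)$; see~\cite[2.5]{bbm}.
\end{example}

Let $C^\bullet$ be the \v{C}ech conerve of the augmentation $C\to k$, so that $C^n\simeq(k\otimes_Ck)^{\otimes n}$.

\begin{lemma}\label{lem:descent}
If $C$ is connected, then each $C^n$ has amplitude $\geq0$ and $C\simeq\Tot C^\bullet$.
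\end{lemma}

\begin{proof}
For $C$-modules $M$ and $M'$, the bar construction gives an exhaustive increasing filtration on $M\otimes_CM'$ with
graded pieces $M\otimes(\overline{C}[1])^{\otimes j}\otimes M'$, $j\geq0$. Since $\overline{C}[1]$ has amplitude $\geq0$,
amplitude bounds add under $\otimes_C$ too. This proves the first claim. The fiber of $C\to\Tot_nC^\bullet$ is the
$(n+1)$-fold tensor power of $\overline{C}$ over $C$ by~\cite[Prop.~2.14]{mnn}. It has amplitude $\geq n+1$, so the limit of
these fibers vanishes.
\end{proof}

\begin{proposition}\label{prop:discrete}
Let $D$ be an augmented algebra such that $\Hh^*D$ is the exterior algebra on a finitely generated projective module
$\Hh^1D$, and let $C$ be connected. Then $\Map_*(D,C)$ is the set of maps of cosimplicial $k$-algebras
$\Hh^0D^\bullet\to\Hh^0C^\bullet$. It injects into $\Hom_K(\Hh^1D\otimes K,\Hh^1C\otimes K)$.
\end{proposition}

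\begin{proof}
The spectral sequence of the bar filtration on $k\otimes_Dk$ has second page $\mathrm{Tor}^{\Hh^*D}(k,k)$. This is the divided
power algebra on $\Hh^1D$, placed in total degree $0$. So each $D^n$ is static and flat.

A coaugmented \v{C}ech conerve is left Kan extended from degrees $-1$ and $0$. By Lemma~\ref{lem:descent}, the
coaugmented object $C\to C^\bullet$ is also right Kan extended from degrees $\geq0$. Computing maps of coaugmented
cosimplicial algebras in these two ways gives
$$\Map_*(D,C)\simeq\Map(D^\bullet,C^\bullet).$$
The right side is a limit of the anima $\Map(D^m,C^n)$, so~\eqref{eq:static} gives the first claim.

The algebra $D\otimes K$ is free on $(\Hh^1D\otimes K)[-1]$, as $K$ has characteristic $0$. Thus, two maps which agree on
$\Hh^1\otimes K$ are homotopic over $K$, and they induce the same map $\Hh^0D^\bullet\to\Hh^0C^\bullet\otimes K$. Each
$\Hh^0C^n$ is torsion-free by Lemma~\ref{lem:descent}, so the two maps are equal.
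\end{proof}

The set in Proposition~\ref{prop:discrete} depends only on the underlying $\E_\infty$-algebras. From now on we work in
$\CAlg_k$.

\section{Formal Picard groups}\label{sec:picard}

Let $\Nil_k$ be the category of augmented commutative $k$-algebras $R=k\oplus I$ such that $I$ is nilpotent and each
$I^j/I^{j+1}$ is finitely generated and projective. It is closed under tensor products and contains the infinitesimal
neighborhoods of the identity in any formal Lie group. So formal Lie groups embed fully faithfully into functors from
$\Nil_k$ to abelian groups. Since $I$ is nilpotent, the functor $-\otimes_Rk$ is conservative on $R$-modules.

\begin{definition}
Let $C\in\CAlg_k$ with $\Hh^0C=k$. For $R\in\Nil_k$, let $\Pic_C(R)$ be the group of equivalence classes of pairs $(M,t)$,
where $M$ is an invertible $C\otimes R$-module and $t\in\Hh^0(M\otimes_Rk)$ is a class inducing an equivalence
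$C\simeq M\otimes_Rk$. Extension of scalars makes this functorial in $R$ and in $C$.
\end{definition}

By conservativity, $(M,t)$ is trivial if and only if $t$ lifts to $\Hh^0M$. The lift is then unique up to $1+I$, because
$\Hh^0(C\otimes R)=R$.

\begin{construction}\label{const:c}
A \emph{small extension} is a quotient $R\to\overline{R}=R/J$ in $\Nil_k$ with $J=I^n$ and $I^{n+1}=0$ for some $n\geq1$.
Suppose that $(M,t)\in\Pic_C(R)$ is trivial over $\overline{R}$, and lift $t$ to $s\in\Hh^0(M\otimes_R\overline{R})$.
The class $t$ identifies $M\otimes_RJ$ with $C\otimes J$. The boundary map of
$M\otimes_RJ\to M\to M\otimes_R\overline{R}$ gives a class
$$c(M,t)=\partial s\in\Hh^1C\otimes J.$$
It does not depend on $s$, since $\partial$ is $R$-linear and $I$ kills its target. It vanishes if and only if $(M,t)$ is
trivial. The map $\partial$ is the first differential in the spectral sequence of the multiplicative filtration $J\subset R$, so
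it obeys the Leibniz rule for tensor products. Hence $c$ is an injective homomorphism
$$c\colon\ker\big(\Pic_C(R)\to\Pic_C(\overline{R})\big)\to\Hh^1C\otimes J,$$
natural in $C$.
\end{construction}

\begin{definition}\label{def:fpg}
A \emph{formal Picard group} of $C$ is a formal Lie group $F$ with an identification $\Lie F=\Hh^1C$ and a homomorphism
$\lambda\colon F\to\Pic_C$ such that, for every small extension, $c\circ\lambda$ is the identity of
$\ker(F(R)\to F(\overline{R}))=\Lie F\otimes J$.
\end{definition}

\begin{lemma}\label{lem:represent}
If $F$ is a formal Picard group of $C$, then $\lambda$ is an isomorphism.
\end{lemma}

\begin{proof}
Induct on the nilpotence order of $I$, the case $R=k$ being trivial. For a small extension, $\lambda$ is bijective over
$\overline{R}$ by induction. It is bijective on the two kernels, because $c$ is injective and $c\circ\lambda$ is bijective.
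As $F(R)\to F(\overline{R})$ is surjective, a diagram chase finishes the proof.
\end{proof}

\begin{corollary}\label{cor:formal}
Let $F$ and $F'$ be formal Picard groups of $C$ and $C'$. For every map $\theta\colon C\to C'$ in $\CAlg_k$ there is a
homomorphism $F\to F'$ of formal Lie groups over $k$ with derivative $\Hh^1(\theta)$.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:represent} and the naturality of $c$.
\end{proof}

\begin{remark}\label{rem:transfer}
If $C\to C'$ is an isomorphism on $\Hh^0=k$ and on $\Hh^1$, then a formal Picard group of $C$ is also one of $C'$,
again by the naturality of $c$.
\end{remark}

\section{Line bundles with connection}\label{sec:connections}

\begin{notation}\label{not:models}
Let $X$ be either an abelian scheme over $k$ or a semistable curve over $k$ with smooth generic fiber. In the second case,
$\Omega^1_X$ means the dualizing sheaf. Let $P_X=\mathrm{Pic}^0_{X/k}$ and let $A_X$ be the identity component of the
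N\'eron model of $\Alb X_K$. These are semiabelian schemes with dual generic fibers, and $P_X$ is also the identity
component of a N\'eron model~\cite[7.4 and 9.4]{blr}. There is an exact sequence of projective modules
\begin{equation}\label{eq:hodge}
0\to\Hh^0(X,\Omega^1_X)\to\Hh^1\dR(X)\to\Hh^1(X,\Oc_X)\to0,
\end{equation}
whose outer terms are $(\Lie A_X)^\vee$ and $\Lie P_X$. For a curve, the Hodge spectral sequence degenerates because its
terms are torsion-free and it degenerates over $K$. The description of the left term is Serre duality together with the
autoduality of the Jacobian.
\end{notation}

\begin{definition}
For $R\in\Nil_k$, let $F_X(R)$ be the group of isomorphism classes of line bundles on $X_R$ equipped with an integrable
connection relative to $R$ and a horizontal trivialization modulo $I$.
\end{definition}

\begin{lemma}\label{lem:extension}
The functor $F_X$ is a formal Lie group, and there are natural exact sequences
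$$0\to\Hh^0(X,\Omega^1_X)\otimes I\to F_X(R)\to\widehat{P}_X(R)\to0.$$
If $X$ is an abelian scheme, then $F_X$ is the formal completion of the universal vector extension $E(P_X)$.
\end{lemma}

\begin{proof}
For abelian schemes this is a theorem of Mazur and Messing~\cite[Ch.~I]{mazur-messing}. Let $X$ be a curve. Only
surjectivity needs an argument. The obstruction to putting a connection on $L\in\widehat{P}_X(R)$ is
$\mathrm{dlog}[L]\in\Hh^1(X,\Omega^1_X)\otimes I$, which lies in a torsion-free module. Over $K$ we can write $[L]=\exp(a)$ with
$a\in\Hh^1(X_K,\Oc)\otimes I$, and the obstruction is $\mathrm{d}a=0$. So the sequence is exact.

Now lift the tautological points of the infinitesimal neighborhoods of the identity in $\widehat{P}_X$. The lifts can be chosen
compatibly, by correcting them with elements of $\Hh^0(X,\Omega^1_X)\otimes I$. This splits the sequence as a sequence of
functors to pointed sets, so $F_X$ is a formal Lie group.
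\end{proof}

\begin{proposition}\label{prop:picard}
The group $F_X$ is a formal Picard group of $\dR(X)$.
\end{proposition}

\begin{proof}
Put $C=\dR(X)$. For $L\in F_X(R)$, let $M(L)=\RG(X_R,L\otimes\Omega^\bullet)$, a $C\otimes R$-module. It is computed by a
bounded \v{C}ech--de Rham complex of flat $R$-modules. So the trivialization of $L$ modulo $I$ gives an equivalence
$t\colon C\simeq M(L)\otimes_Rk$. The multiplication map
$$M(L)\otimes_{C\otimes R}M(L')\to M(L\otimes L')$$
is an equivalence after applying $-\otimes_Rk$, hence is an equivalence. Thus, $M(L)$ is invertible and
$\lambda(L)=(M(L),t)$ defines a homomorphism $F_X\to\Pic_C$.

Consider a small extension, and suppose that $L$ has a horizontal trivialization $s$ over $\overline{R}$. On an affine
cover, lift $s$ to generators $e_i$ of $L$ and write $e_j=(1+a_{ij})e_i$ and $\nabla e_i=\eta_ie_i$. Then $(a_{ij},\eta_i)$ is
a \v{C}ech--de Rham cocycle with coefficients in $J$. This is the usual identification of
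$\ker(F_X(R)\to F_X(\overline{R}))$ with $\Hh^1C\otimes J$. On the other hand, $\partial s$ is represented by the coboundary
$(e_j-e_i,\nabla e_i)$ of the cochain $(e_i)$, which is the same cocycle. So $c\circ\lambda$ is the identity.
\end{proof}

\section{Algebraization}\label{sec:algebraization}

\begin{theorem}[{Bost~\cite[Thm.~2.3]{bost}}]\label{thm:bost}
Let $G$ be a smooth group scheme of finite type over $k$ and let $\mathfrak{h}\subseteq\Lie G_K$ be a Lie subalgebra. Suppose
that, for all but finitely many primes $v$, the reduction of $\mathfrak{h}\cap\Lie G$ modulo $v$ is closed under $p$th powers,
where $p$ is the residue characteristic. Then $\mathfrak{h}$ is the Lie algebra of a connected algebraic subgroup of $G_K$.
\end{theorem}

\begin{theorem}[Multiplicative maps are algebraic in degree one]\label{thm:algebraic}
Let $X$ and $Y$ be smooth proper $k$-schemes with geometrically connected fibers and let
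$\theta\colon\dR(Y)\to\dR(X)$ be a map in $\CAlg_k$. There is a unique $f\in\Hom(\Alb X_K,\Alb Y_K)\otimes\Q$ such that
$\Hh^1(\theta)\otimes K=f^*$.
\end{theorem}

\begin{proof}
In characteristic $0$, a homomorphism of abelian varieties is determined by its effect on $\Hh^1_{\dR}$. This gives uniqueness.
By uniqueness and Galois descent, we may replace $K$ by a finite extension. We may also invert finitely many primes.
So we may assume that there are maps $X\to A$ and $Y\to B$ to abelian schemes which extend the Albanese maps and induce
isomorphisms on $\Hh^1_{\dR}$.

Put $E_X=E(A^\vee)$ and $E_Y=E(B^\vee)$. By Lemma~\ref{lem:extension}, Proposition~\ref{prop:picard}, and
Remark~\ref{rem:transfer}, their formal completions are formal Picard groups of $\dR(X)$ and $\dR(Y)$.
Corollary~\ref{cor:formal} gives a homomorphism $\widehat{E}_Y\to\widehat{E}_X$ over $k$ with derivative $\Hh^1(\theta)$.
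In characteristic $p$, the derivative of a homomorphism of formal groups commutes with $p$th powers. So
Theorem~\ref{thm:bost} applies to the graph of $\Hh^1(\theta)$.

We finish as in~\cite[7.4.3]{andre}, working over $K$. The graph is the Lie algebra of a connected subgroup
$H\subseteq E_Y\times E_X$. The projection $H\to E_Y$ is an isogeny, of degree $n$ say, and multiplication by $n$ on $H$
factors through it. We obtain $u\colon E_Y\to E_X$ with derivative $n\Hh^1(\theta)$. A vector group has no non-zero map to an
abelian variety, so $u$ covers a homomorphism $h^\vee\colon B^\vee\to A^\vee$. The difference $u-E(h^\vee)$ lands in a vector
group. It is zero, since $\Hom(E_Y,\mathbf{G}_a)=0$ by the universal property of $E_Y$. Therefore $n\Hh^1(\theta)=h^*$.
\end{proof}

\section{Denominators}\label{sec:denominators}

For a prime $v$ of $k$ with residue characteristic $p$ and absolute ramification index $e$, let $m(v)$ be the number of
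integers $j\geq0$ with $p^j(p-1)\leq e$. Thus, $m(v)=0$ if $e<p-1$, and $m(v)=1$ if $p=2$ and $e=1$.
Let $L$ be the completion of the maximal unramified extension of $K_v$ and let $\Oc_L$ be its ring of integers.
The next lemma is standard.

\begin{lemma}\label{lem:torsion}
Let $F$ be a formal Lie group over $\Oc_L$. The $p$-power torsion in the group of points of $F$ with coordinates in the
maximal ideal is killed by $p^{m(v)}$.
\end{lemma}

\begin{proof}
Multiplication by $p$ factors through Frobenius modulo $p$. So $[p](x)=p\,g(x)+h(x_1^p,\ldots,x_d^p)$, where $h(0)=0$ and
$g(x)\equiv x$ modulo terms of degree $2$. Let $\nu(x)$ be the least valuation of a coordinate of $x$, normalized by
$\nu(p)=e$. If $x\neq0$ and $\nu(x)>e/(p-1)$, then $\nu([p]x)=\nu(x)+e$, and so $x$ is not $p$-power torsion. Hence a non-zero
torsion point has $1\leq\nu(x)\leq e/(p-1)$, and then $\nu([p]x)\geq p\,\nu(x)$. If $x$ has order $p^m$ with $m\geq 1$, we get
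$p^{m-1}\leq\nu([p^{m-1}]x)\leq e/(p-1)$.
\end{proof}

\begin{proposition}\label{prop:integral}
Let $X$ and $Y$ be as in Notation~\ref{not:models} and let $\theta\colon\dR(Y)\to\dR(X)$ be a map in $\CAlg_k$. Let $f$ be
given by Theorem~\ref{thm:algebraic}, applied over the locus where $X$ and $Y$ are smooth. For every prime $v$ of $k$
over $p$,
$$p^{m(v)}f\in\Hom(\Alb X_K,\Alb Y_K)\otimes\Z_{(p)}.$$
\end{proposition}

\begin{proof}
Write $nf=h$ with $h$ a homomorphism. It extends to $h\colon A_X\to A_Y$, and its dual extends to $h^\vee\colon P_Y\to P_X$.
Let $T_X$ be the $p$-adic Tate module of $P_X$ over $\overline{L}$, and let $T_X^0\subseteq T_X$ be the Tate module of the formal
group $\widehat{P}_X$. Let $V_X$ and $V_X^0$ be their rationalizations. Then $T^0_X$ is saturated, and $V_X^0/T_X^0$ is the group
of $p$-power torsion points of $\widehat{P}_X$.

Let $M_X$ be the maximal formal subtorus of $\widehat{A}_X$ over $\Oc_L$. The Weil pairing identifies $T_X/T_X^0$ with the
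character lattice of $M_X$. For an abelian scheme this is Cartier duality, and in the semiabelian case one also uses
Grothendieck's orthogonality theorem~\cite{sga7}. In particular, $\mathrm{Gal}(\overline{L}/L)$ acts trivially on $T_X/T_X^0$.
The same holds for $Y$. We study $f^\vee\colon V_Y\to V_X$ in three steps.

First, $f^\vee(T_Y^0)\subseteq T_X^0$. Indeed, Corollary~\ref{cor:formal} and Proposition~\ref{prop:picard} give a homomorphism
$F_Y\to F_X$ over $k$ with derivative $f^*$. The map $f^*$ preserves the Hodge filtration. So the composite
$F_Y\to F_X\to\widehat{P}_X$ has derivative zero on the kernel in Lemma~\ref{lem:extension}, and thus vanishes there.
It descends to $g\colon\widehat{P}_Y\to\widehat{P}_X$. Comparing derivatives shows that $ng$ is the formal completion of
$h^\vee$. So $f^\vee$ agrees on $T^0_Y$ with the map induced by $g$.

Second, $f^\vee$ carries $T_Y/T_Y^0$ into $T_X/T_X^0$. The left term of~\eqref{eq:hodge} is saturated, so $\Hh^1(\theta)$
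carries $(\Lie A_Y)^\vee$ into $(\Lie A_X)^\vee$. Hence $\Lie h$ is divisible by $n$. Over $\Oc_L$, the module $\Lie M_Y$ is a direct
summand of $\Lie A_Y$. So the derivative of $h\colon M_X\to M_Y$ is divisible by $n$. The Lie algebra of a formal torus is the
dual of its character lattice tensored up to $\Oc_L$. Therefore the map on character lattices is divisible by $n$, as claimed.

Third, these two facts show that $f^\vee$ induces a Galois-equivariant map
$$T_Y/T_Y^0\to(T_X+V_X^0)/T_X\cong V_X^0/T_X^0.$$
The action on the source is trivial, so the image consists of $L$-rational torsion points of $\widehat{P}_X$. By
Lemma~\ref{lem:torsion}, $p^{m(v)}f^\vee(T_Y)\subseteq T_X$. A homomorphism which is divisible by $p^a$ on the Tate module kills
the $p^a$-torsion, and so is divisible by $p^a$. Thus, $p^{m(v)}f^\vee$ is $p$-integral, and so is its dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
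Part (1) follows from Example~\ref{ex:connected}, Proposition~\ref{prop:discrete}, and Theorem~\ref{thm:algebraic}.
For part (2), we may therefore view $\Map_*(\dR(B),\dR(A))$ as a subset of $\Hom(A,B)\otimes\Q$. Every prime $v$ of $k$ is
unramified and has odd residue characteristic, so $m(v)=0$. By Proposition~\ref{prop:integral}, the subset is contained in
$\Hom(A,B)\otimes\Z[1/N]$. Conversely, $[N]^*$ acts on $\Hh^i\dR(B)$ by $N^i$ and is thus an equivalence. The element $h/N^a$
is realized by $h^*\circ([N^a]^*)^{-1}$.
\end{proof}

\section{Curves}\label{sec:curves}

In this section we assume that $k$ has a prime above every rational prime, so that $k^\times\cap\Q=\{\pm1\}$. Let
$w=\prod_pp^{m_p}$, where $m_p$ is the minimum of $m(v)$ over the primes $v$ of $k$ above $p$. For $k=\Z$, we have $w=2$.

\begin{theorem}\label{thm:torelli}
Let $X$ and $Y$ be semistable curves over $k$ with smooth generic fibers of genus $g\geq2$ and Jacobians $J_X$ and $J_Y$ over $K$.
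Suppose that $\dR(X)\simeq\dR(Y)$ in $\CAlg_k$.
\begin{enumerate}
\item[{\em (a)}] There is an isogeny $J_X\to J_Y$ whose kernel is killed by $w^2$.
\item[{\em (b)}] If $J_X[p]$ is an irreducible $\mathrm{Gal}(\overline{K}/K)$-module for each $p$ dividing $w$, then $X_K\cong Y_K$.
\end{enumerate}
\end{theorem}

\begin{proof}
An equivalence $\theta\colon\dR(Y)\to\dR(X)$ and its inverse give a quasi-isogeny $f\colon J_X\to J_Y$ and its inverse. By
Proposition~\ref{prop:integral}, both $wf$ and $wf^{-1}$ are homomorphisms. This proves (a).

For (b), $f$ is an isomorphism on $p$-adic Tate modules when $p\nmid w$. When $p\mid w$, irreducibility implies that all
Galois-stable lattices in $V_pJ_X$ are homothetic. So $f=rf_0$ with $r\in\Q^\times$ and $f_0$ an isomorphism. Both $f$ and $f_0$
identify $\Lie A_X$ with $\Lie A_Y$, the first by~\eqref{eq:hodge} and the second by the N\'eron property. Thus, $r$ is a unit of $k$,
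so $r=\pm1$ and $f$ is an isomorphism.

On $\Hh^2=k$, the map $\theta$ is multiplication by a unit $u$. The cup product on $\Hh^1_{\dR}$ of a curve is the pairing attached
to the canonical polarization of its Jacobian. So $f^\dagger f$ acts on $\Hh^1_{\dR}$ as the scalar $u$, where $f^\dagger$ is the
adjoint of $f$ for the two polarizations. The trace $2gu$ of $f^\dagger f$ is a positive integer, by positivity of the Rosati
involution. Hence $u=1$, and $f$ is an isomorphism of principally polarized abelian varieties. The Torelli theorem over $K$
(see Serre's appendix to~\cite{lauter}) gives $X_K\cong Y_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
A coconnective $\E_\infty$-ring has a contractible anima of $\Z$-algebra structures, so the given equivalence is $\Z$-linear.
Apply Theorem~\ref{thm:torelli} with $w=2$.
\end{proof}

\begin{remark}
Corollary~\ref{cor:formal} only uses that extension of scalars along $\theta$ is a monoidal functor. So
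Theorems~\ref{thm:algebraic} and~\ref{thm:torelli} hold for maps of $\E_2$-$k$-algebras.
\end{remark}

\section{Higher degrees and K3 surfaces}\label{sec:higher}

Over $\overline{\F}_p$, the infinitesimal cohomology of a smooth proper variety is its mod $p$ \'etale cohomology with scalars
extended; see~\cite[Sec.~10]{antieau}. We show that the multiplication on de Rham cohomology recovers this, and even its
$p$-adic refinement. For an anima $Z$ and $D\in\CAlg_{\F_p}$, put $Z(D)=\Map_{\CAlg_{\F_p}}(\F_p^Z,D)$.

\begin{proposition}\label{prop:unitroot}
Let $W$ be smooth over $\overline{\F}_p$ and let $Z=K(\Z/p^m,n)$ with $m,n\geq1$. There is a natural isomorphism of groups
$\Hh^n_{\et}(W,\Z/p^m)\cong\pi_0Z(\dR(W))$.
\end{proposition}

\begin{proof}
By a theorem of Mandell~\cite{mandell} (see also~\cite[Sec.~2.2]{dag13}), the cochain algebra of $K(\Z/p,n)$ is obtained from
the free $\E_\infty$-$\F_p$-algebra on a class $x$ of degree $n$ by attaching one cell along $x-P^0x$. So there is a fiber sequence
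$$K(\Z/p,n)(D)\to\Omega^\infty D[n]\to\Omega^\infty D[n],$$
in which the second map induces $1-P^0$ on homotopy groups. By the Eilenberg--Moore theorem, the fiber sequences
$K(\Z/p^{m+1},n)\to K(\Z/p^m,n)\to K(\Z/p,n+1)$ give pushouts on cochains. Hence $\F_p^Z$ is compact, and $Z(D)$ is truncated
when $D$ is coconnective.

It follows that $U\mapsto Z(\dR(U))$ is a truncated sheaf of anima on the \'etale site of $W$. It receives a map from the
constant sheaf $Z$. It suffices to show that this map is an equivalence on stalks, and by the fiber sequences we may
take $m=1$. By compactness, a stalk is $Z(D)$, where $D$ is the de Rham complex of a strict henselization of $W$.
This is a strictly commutative dga, so $P^0$ vanishes on $\Hh^iD$ for $i>0$. On $\Hh^0D$, which is a strictly henselian ring,
$P^0$ is the Frobenius, and $1-P^0$ is surjective with kernel $\F_p$. So $Z(D)\simeq K(\Z/p,n)$.
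\end{proof}

\begin{corollary}\label{cor:unitroot}
Let $X$ and $Y$ be smooth and projective over $k$ with $\dR(X)\simeq\dR(Y)$ in $\CAlg_k$. For every prime $v$ and every $n$,
the Weil polynomials of $X_v$ and $Y_v$ in degree $n\geq 1$ have the same $p$-adic unit roots, with multiplicities.
\end{corollary}

\begin{proof}
Extend scalars to an algebraic closure of the residue field. The resulting equivalence of $\E_\infty$-$\F_p$-algebras is
Galois-equivariant. Proposition~\ref{prop:unitroot} gives compatible Galois-equivariant isomorphisms on $\Hh^n_{\et}(-,\Z/p^m)$
for all $m$. The eigenvalues of geometric Frobenius on $\Hh^n_{\et}(-,\Q_p)$ are the unit roots of the Weil polynomial,
by~\cite[II.5]{illusie} and~\cite{katz-messing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
We may enlarge $K$ and $N$. So we may assume that $X$ and $Y$ are projective, and that Galois acts trivially on
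$\Hh^2(-,\Z_3(1))/3$ for both generic fibers. By Bogomolov--Zarhin~\cite{bogomolov-zarhin}, we may also assume that $X$ has
ordinary reduction at a set of primes of density one.

Let $v\nmid3$ be such a prime, with residue field $\F_q$. The Weil polynomial of $X_v$ in degree $2$ has exactly one unit
root $\alpha$. By Corollary~\ref{cor:unitroot}, so does that of $Y_v$, with the same $\alpha$. For both surfaces, the other roots are
$q^2/\alpha$ and twenty roots of slope $1$. Let $\mu(T)$ be the minimal polynomial of $\alpha$ over $\Q$. It also vanishes at the
complex conjugate $q^2/\alpha$. If $\beta$ is a root of any other irreducible factor, then all conjugates of $\beta$ have slope $1$.
So $\beta/q$ is an algebraic integer whose conjugates have absolute value $1$, that is, a root of unity. It is an eigenvalue of a
matrix congruent to $1$ modulo $3$, so it equals $1$. Both Weil polynomials are therefore $\mu(T)(T-q)^{22-\deg\mu}$.

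By Chebotarev's theorem, the two $3$-adic Galois representations on $\Hh^2$ have the same semisimplification. The Mumford--Tate
conjecture holds for a K3 surface~\cite{andre-hk}, and for the direct sum of the two motives by Commelin's theorem~\cite{commelin}.
That is, the identity component of the $3$-adic monodromy group of the sum is the base change of its Mumford--Tate group. This
group is reductive, so the two representations are semisimple and hence isomorphic. An isomorphism between them is invariant
under the Mumford--Tate group, so it is a $\Q_3$-linear combination of morphisms of Hodge structures. The determinant is thus a
non-zero polynomial on the $\Q$-vector space of such morphisms, and one of them is an isomorphism.
\end{proof}

\section{Breuil--Kisin cohomology}\label{sec:bk}

Now let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$ and completed algebraic closure $C$. Choose compatible
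$p$-power roots of the uniformizer and let $G_\infty\subset G_K$ be their stabilizer. They define a $G_\infty$-invariant map
$\Sg\to C^\flat$. For $X$ smooth and proper over $\Oc_K$, base change and the \'etale comparison theorem give a
$G_\infty$-equivariant equivalence of $\E_\infty$-$C^\flat$-algebras
\begin{equation}\label{eq:etale}
\RG_\Sg(X)\otimes_\Sg C^\flat\simeq\RG_{\et}(X_C,\F_p)\otimes_{\F_p}C^\flat;
\end{equation}
see~\cite[Thms.~1.8 and 17.2]{prisms} and~\cite[Thm.~14.3]{bms}. For a curve $X$, let $\Pi_X$ be the maximal pro-$p$ quotient of
$\pi_1(X_C)$, with its outer action of $G_K$.

\begin{lemma}\label{lem:tannaka}
An equivalence $\RG_\Sg(X)\simeq\RG_\Sg(Y)$ in $\CAlg_\Sg$ induces a $G_\infty$-equivariant outer isomorphism $\Pi_X\cong\Pi_Y$.
\end{lemma}

\begin{proof}
Let $D$ be the algebra~\eqref{eq:etale}. It is the endomorphism algebra of the constant sheaf $C^\flat$ on $X_C$, where $C^\flat$ is
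discrete. So perfect $D$-modules are equivalent, as a symmetric monoidal $\infty$-category, to the thick subcategory generated by
this sheaf. The finite iterated extensions of $D$ correspond to unipotent local systems. In characteristic $p$, these are the
finite-dimensional continuous $C^\flat$-representations of $\Pi_X$. Thus, $D$ functorially determines this Tannakian category.

Since $C^\flat$ is algebraically closed and $\Pi_X$ is profinite, all fiber functors are isomorphic. So tensor equivalences, linear or
semilinear, determine outer isomorphisms of the groups. The semilinear action of $G_\infty$ on $D$ gives its outer action on $\Pi_X$.
An equivalence defined over $\Sg$ commutes with these semilinear actions.
\end{proof}

Let $\Pi$ be the pro-$p$ completion of a surface group of genus $g\geq2$, with lower central series $\Gamma_m$. Let $U_n$ be the
$\Q_p$-unipotent completion of $\Pi/\Gamma_{n+1}$ and let $\mathfrak{u}_n$ be its Lie algebra. The following fact is familiar in
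anabelian geometry.

\begin{lemma}\label{lem:inner}
An automorphism $a$ of $\Pi$ which is inner on $U_n(\Q_p)$ for all $n$ is inner.
\end{lemma}

\begin{proof}
By Labute~\cite{labute}, the graded Lie algebra $\mathfrak{l}=\bigoplus\Gamma_m/\Gamma_{m+1}$ is $\Z_p$-free, with generators $x_i,y_i$
and the one relation $\sum[x_i,y_i]=0$. We claim that $\mathfrak{l}/p$ has no center. Its enveloping algebra has a basis of words
not containing $y_1x_1$, and this set of words is stable under multiplication by $x_2$ or $y_2$ on either side. So a central element
of degree $m>0$ commutes with $x_2$ and $y_2$ in the free associative algebra. It is then a multiple of both $x_2^m$ and $y_2^m$,
hence zero.

Suppose that $a$ is the identity on $\Pi/\Gamma_{m+1}$, which holds for $m=1$. On $U_{m+1}(\Q_p)$ it is conjugation by some $z$.
As $\mathfrak{l}[1/p]$ has no center, $z$ lies in the $m$th term of the lower central series. Its class $z_m\in\mathfrak{l}_m[1/p]$ satisfies
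$[z_m,\mathfrak{l}_1]\subseteq\mathfrak{l}_{m+1}$. By the claim, $z_m\in\mathfrak{l}_m$. After composing $a$ with conjugation by an element of
$\Gamma_m$, it is the identity on $\Pi/\Gamma_{m+2}$. These corrections converge, so $a$ is inner.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bk}]
Suppose that the cohomologies are equivalent. Use Lemma~\ref{lem:tannaka} to identify $\Pi_X$ and $\Pi_Y$ with one group $\Pi$.
The two outer actions $\rho_X,\rho_Y\colon G_K\to\mathrm{Out}(\Pi)$ agree on $G_\infty$. We show that they are equal.

Choose a finite unramified extension $K'$ over which both curves have a point. Since $G_K=G_\infty\cdot G_{K'}$, it suffices to
compare the actions on $G_{K'}$. The base points lift them to two actions on $\mathfrak{u}_n$, both crystalline because the curves
have good reduction~\cite{aik,olsson}. Choose a faithful representation $W$ of the algebraic group $\mathrm{Out}(\mathfrak{u}_n)$. As a
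representation of $\mathrm{Aut}(\mathfrak{u}_n)$, it is a subquotient of a sum of tensor powers of $\mathfrak{u}_n$ and its dual. So both
actions of $G_{K'}$ on $W$ are crystalline, and they agree on $G_\infty\cap G_{K'}$. Restriction to this subgroup is fully faithful on
crystalline representations, by Kisin~\cite[Cor.~2.1.14]{kisin}. Hence the two actions on $W$ are equal. This holds for all $n$, so
$\rho_X=\rho_Y$ by Lemma~\ref{lem:inner}.

Mochizuki's theorem~\cite[Thm.~A]{mochizuki} says that a $G_K$-equivariant outer isomorphism between the geometric pro-$p$
fundamental groups of hyperbolic curves over $K$ comes from an isomorphism of the curves. So $X_K\cong Y_K$, and $X\cong Y$ by the
uniqueness of smooth proper models. The converse is functoriality.
\end{proof}

\end{document}
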